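# Every closed Reeb orbit on a three-manifold lies in a null-homologous Reeb link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every contact form on a closed connected three-manifold, the homology classes of positively weighted sums of closed Reeb orbits form a group. In particular, the strong Weinstein conjecture of Abbas, Cieliebak and Hofer holds in dimension three. On the way we prove that every Reeb flow on a closed three-manifold has a Birkhoff section. This also completes the proof of the "two or infinity" conjecture. No nondegeneracy is assumed.

## 1. Introduction

Let $Y$ be a closed connected three-manifold and $\lambda$ a smooth contact form on it, with kernel $\xi$, Reeb field $R$ and flow $\phi^t$. A *closed orbit* $\gamma$ always means a simple one, and $T(\gamma)$ is its period. An *orbit set* is a finite sum $\alpha=\sum a_i\gamma_i$ with positive integers $a_i$. Its *action* is $\sum a_iT(\gamma_i)$. Let $\mathcal O(\lambda)\subset H_1(Y;\mathbb Z)$ be the set of classes of orbit sets, the empty one included.

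### Previous results

Taubes [T2, Theorem 1.1] proved two statements.

- If $e\ne0$ and the Seiberg–Witten Floer homology associated with $e\in H^2(Y;\mathbb Z)$ is nonzero, then $PD(e)\in\mathcal O(\lambda)$.
- The class $0$ is represented by a nonempty orbit set, provided that the Floer homology for $e=0$ has at least two generators or vanishes over $\mathbb Q$.

The *strong Weinstein conjecture* [ACH] says that a nonempty null-homologous orbit set always exists. It was also known when $\xi$ is overtwisted or $\pi_2(Y)\neq0$ [Ho], when $\xi$ is planar [ACH], when $c_1(\xi)$ is torsion [T1], and under certain cobordism hypotheses [GZ]. Hutchings's May 2026 survey [Hu3, §1.2] lists the general case as open.

A *Birkhoff section* is a compact immersed surface whose boundary covers closed orbits, whose interior is embedded and transverse to $R$, and which meets every orbit segment of some fixed length. Birkhoff sections were known to exist for strongly nondegenerate forms [CM] and for generic forms [CDHR]. Nondegenerate forms were known to have the weaker structure of a broken book [CDR].

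The number of closed orbits was known to be two or infinite when $\lambda$ is nondegenerate [CDR] or $c_1(\xi)$ is torsion [CHHL]. The remaining case is listed as open in [Hu3, §1.5].

### New results

The following hold for every $(Y,\lambda)$.

**Theorem A.** *Every closed orbit occurs in an orbit set whose class in $H_1(Y;\mathbb Z)$ is zero. Hence the strong Weinstein conjecture holds in dimension three, and $\mathcal O(\lambda)$ is a subgroup of $H_1(Y;\mathbb Z)$.*

This improves both halves of Taubes's theorem. The hypothesis for the class $0$ is removed. Moreover, every integer combination of his classes $PD(e)$, with coefficients of either sign, is represented by a nonempty orbit set.

**Theorem B.** *The Reeb flow has a Birkhoff section.*

**Corollary C.** *There are either exactly two or infinitely many closed orbits.*

### Method

The main new step is Proposition 3.3. We make a given orbit $\gamma$ elliptic on a tiny scale and put the base point of the $U$-map of embedded contact homology (ECH) next to it. Each application of $U$ then strictly lowers Hutchings's knot filtration [Hu2]. A pigeonhole argument shows that either $\gamma$ occurs with high multiplicity, or some difference of orbit sets links $\gamma$ many times.

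This gives Theorem B. Surface dynamics on the Birkhoff section then bounds the linking from above. That forces high multiplicities, which give Theorem A.

The use of $U$-curves through arbitrary points to build sections comes from [CDR]. Base points approaching an orbit are used for a different purpose in [Sh].

## 2. Linking classes

Let $\mathcal M$ be the compact convex set of invariant probability measures. We identify a closed orbit $\gamma$ with the invariant measure of mass $T(\gamma)$ that it carries. An invariant measure $\mu$ has a class $[\mu]\in H_1(Y;\mathbb R)$, which pairs with a closed form $\beta$ by $\int\beta(R)\,d\mu$.

Let $B$ be a finite union of closed orbits. Let $Y_B$ be the compact manifold obtained by blowing up each component of $B$ to its torus of normal directions. The flow extends smoothly to $Y_B$.

A *linking class* is an element $y\in H^1(Y\setminus B;\mathbb R)$ for some $B$. We identify $y$ with its restrictions for larger $B$. With $m_\delta$ the meridian of $\delta$, oriented by $d\lambda$, put
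$$\partial y=\sum_{\delta\subset B}y(m_\delta)\,\delta,\qquad \|\partial y\|=\sum_{\delta\subset B}|y(m_\delta)|\,T(\delta).$$
Then $\partial y=0$ exactly when $y$ comes from $H^1(Y;\mathbb R)$.

Represent $y$ by a closed form $\zeta$ on $Y_B$. Lift an invariant measure $\mu$ to an invariant measure $\hat\mu$ on $Y_B$, and set
$$\langle y,\mu\rangle=\int\zeta(R)\,d\hat\mu .$$
This does not depend on the lift, because a circle homeomorphism has a unique rotation number. It is unchanged when $B$ is enlarged. It is continuous on $\mathcal M$, because lifts have convergent subsequences.

Take tubular coordinates $(t,w)\in\mathbb R/\mathbb Z\times\mathbb C$ around a closed orbit $\gamma$. Let $\theta_\gamma$ be the rotation number of the linearized flow, in turns per period, and let $\ell=\{w=\text{const}\}$ be a nearby longitude. Then
$$\langle y,\gamma\rangle=y(\ell)+\theta_\gamma\,y(m_\gamma).\tag{2.1}$$
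We call $y$ *nonnegative*, or *positive*, if $\langle y,\cdot\rangle$ is so on all of $\mathcal M$.

**Lemma 2.1.** *There is $C=C(Y,\lambda)$ such that $|\langle y,\nu\rangle|\le C\|\partial y\|$ for every linking class $y$ and every $\nu\in\mathcal M$ with $[\nu]=0$.*

*Proof.* Put $a=\|\partial y\|$. Fix a finite cover of $Y$ by flow boxes. Then fix a finite cover by open sets $W_i$ of much smaller diameter, each lying well inside one of the boxes. Let $w_i$ be the transverse coordinate of that box.

In the box, $B$ consists of strands $w_i=b$, and the sum of $|y(m)|$ over the strands is $O(a)$. Put
$$\zeta_i=\frac1{2\pi}\sum_{\text{strands}} y(m)\,d\arg(w_i-b).$$
Then $\zeta-\zeta_i=du_i$ on the blown-up box. Since $\zeta_i(R)=0$, we have $\zeta(R)=Ru_i$.

Two generic points of $W_i\cap W_j$ are joined in both boxes, avoiding $B$, by a flow segment followed by a short geodesic uniformly transverse to $R$. Both $\zeta_i$ and $\zeta_j$ vanish on the flow segment. The images of the geodesic under $w_i$ and $w_j$ are graphs over lines, so each argument changes by at most $2\pi$ along it. Hence $u_i-u_j=c_{ij}+O(a)$ on $W_i\cap W_j$, for constants $c_{ij}=-c_{ji}$.

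The Čech coboundary of $(c_{ij})$ is $O(a)$. The cover is finite and fixed, so a change of size $O(a)$ makes $(c_{ij})$ a cocycle. Let $(\chi_i)$ be a partition of unity subordinate to $(W_i)$. The forms $-\sum_ic_{ij}\,d\chi_i$ on $W_j$ then patch to a closed form $\beta$ on $Y$. On $W_j$,
$$\zeta(R)-R\Big(\sum_i\chi_iu_i\Big)=-\sum_i(R\chi_i)(u_i-u_j)=\beta(R)+O(a).$$
Integrate against $\hat\nu$ and use $[\nu]=0$. ∎

## 3. Nonnegative linking classes

### 3.1 Input from ECH

See [Hu1] for background. Fix $\Gamma\in H_1(Y;\mathbb Z)$ with $c_1(\xi)+2PD(\Gamma)$ torsion.

**Fact 3.1.** *The form $\lambda$ has orbit sets of class $\Gamma$ with arbitrarily large action. Moreover, there is $c>0$ with the following property. Let $\lambda'$ be nondegenerate and sufficiently $C^1$-close to $\lambda$. Let $z$ lie on no closed orbit of $\lambda'$, let $J$ be a generic $\lambda'$-compatible almost complex structure on $\mathbb R\times Y$, and let $K\ge1$. Then there are:*

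- *orbit sets $\alpha_0,\dots,\alpha_K$ of $\lambda'$, of class $\Gamma$ and action at most $c\sqrt K$;*
- *$J$-holomorphic curves $C_1,\dots,C_K$ through $(0,z)$, without trivial cylinder components, such that $C_k$ together with some trivial cylinders is a current from $\alpha_k$ to $\alpha_{k-1}$.*

Indeed, Taubes's isomorphism with Seiberg–Witten Floer cohomology gives nonzero classes $\sigma_k\in ECH(Y,\xi,\Gamma)$ with $U\sigma_{k+1}=\sigma_k$ [CH, §2]. Their spectral invariants are actions of orbit sets of class $\Gamma$ [CH, §3], and they satisfy $c_{\sigma_k}(\lambda)^2/k\to2\int\lambda\wedge d\lambda$ [CHR].

Gray's theorem identifies $\lambda'$, by an isotopy, with a form $e^g\lambda$ where $|g|\le1$. By monotonicity of spectral invariants, $\sigma_K$ is represented for $\lambda'$ by a cycle of action at most $c\sqrt K$. The chain map $U$ counts currents through $(0,z)$, and its $K$-th power is nonzero on this cycle. This gives the $\alpha_k$ and the $C_k$.

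Each curve $C=C_k$ defines an integral linking class $y_C$ for $\lambda'$. Its value on a loop is the intersection number of $C$ with $\mathbb R\times(\text{loop})$, and $\partial y_C=\alpha_k-\alpha_{k-1}$.

Let $\gamma$ be a closed orbit of $\lambda'$. The projection of $C$ meets a thin torus around $\gamma$ in meridians, which come from intersections with $\mathbb R\times\gamma$, and in one curve for each end at $\gamma$. Write $q$ for the multiplicity of an end and $\omega$ for its winding number. Then (2.1) gives
$$\langle y_C,\gamma\rangle=\#\big(C\cap(\mathbb R\times\gamma)\big)+\sum_{\text{positive ends at }\gamma}(q\theta_\gamma-\omega)+\sum_{\text{negative ends at }\gamma}(\omega-q\theta_\gamma).\tag{3.1}$$
Every term is nonnegative. This follows from positivity of intersections and the winding bounds of [HWZ]: $\omega\le\lfloor q\theta_\gamma\rfloor$ at positive ends and $\omega\ge\lceil q\theta_\gamma\rceil$ at negative ends. It is the computation behind the knot filtration in [Hu2].

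### 3.2 Approximating forms

**Lemma 3.2.** *Let $\mathcal D$ be a countable set of closed orbits, possibly with a distinguished member $\gamma_*$. There are nondegenerate forms $\lambda_n$ converging to $\lambda$ in $C^1$, and in $C^\infty$ on compact sets disjoint from $\gamma_*$, with the following properties.*

*(a) Each $\gamma\in\mathcal D$, simply covered, is a limit of closed orbits $\gamma_n$ of $\lambda_n$, and $\theta_{\gamma_n}\to\theta_\gamma$.*

*(b) If closed orbits $\delta_n\ne\gamma_n$ of $\lambda_n$ converge to the $q$-fold cover of $\gamma\in\mathcal D$, then $\delta_n$ winds $q\theta_\gamma$ times around $\gamma_n$ for large $n$.*

*(c) For $\gamma=\gamma_*$ we have $\gamma_n=\gamma_*$, with irrational rotation number $\theta_n$. It is the core of a closed $\lambda_n$-invariant solid torus $V_n$ in which all other orbits are recurrent and not closed.*

*Proof.* Near $\gamma_*$ choose coordinates, with $w=x_1+ix_2$, such that
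$$\lambda=H\,dt+\tfrac12(x_1dx_2-x_2dx_1),\qquad H=T(\gamma_*)+Q_0(t,w)+H_3(t,w).$$
Here $Q_0$ is quadratic in $w$ and $H_3=O(|w|^3)$. Trajectories, parametrized by $t$, solve Hamilton's equation for $H$.

Choose a smooth path $Q_\sigma$, $0\le\sigma\le1$, of periodic quadratic Hamiltonians, all with rotation number $\theta_{\gamma_*}$, such that the monodromy of $Q_1$ has trace in $[-2,2]$. If $\gamma_*$ is not hyperbolic, take the constant path. If it is hyperbolic, deform the monodromy through hyperbolic matrices to $\pm\mathrm{Id}$. The rotation number then stays in $\frac12\mathbb Z$, so it is constant.

Choose periodic quadratic Hamiltonians $E_n\to0$ such that $Q_1+E_n$ is elliptic with irrational rotation number. Choose cutoffs $\sigma_n(r)\in[0,1]$ that equal $1$ near $r=0$, have supports shrinking to $0$, and satisfy $r|\sigma_n'(r)|\le1/n$. With $\sigma_n=\sigma_n(|w|)$, replace $H$ by
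$$T(\gamma_*)+Q_{\sigma_n}+\sigma_nE_n+(1-\sigma_n)H_3 .$$
The new forms converge to $\lambda$ in $C^1$. Very near $\gamma_*$ the new equation is linear and irrationally elliptic, which gives (a) for $\gamma_*$ and (c).

Let $\dot w=A_\sigma(t)w$ be the equation of $Q_\sigma$. The new equation is
$$\dot w=A_{\sigma_n(|w|)}(t)\,w+o(|w|)\qquad(n\to\infty,\ w\to0).\tag{3.2}$$
Suppose $w_n\to0$ are nonzero $q$-periodic solutions. By Gronwall's inequality, $|w_n(t)|/|w_n(0)|$ is bounded above and below. So the oscillation of $\sigma_n(|w_n(t)|)$ tends to $0$. Every subsequential limit of $w_n/|w_n(0)|$ is therefore a nonzero $q$-periodic solution of some equation $\dot w=A_\sigma w$. Such a solution has winding number $q\theta_{\gamma_*}$. This proves (b) for $\gamma_*$.

We may assume that this modification misses the first $n$ other members of $\mathcal D$. Make those orbits nondegenerate by a $C^\infty$-small perturbation near them that preserves them. Then make the whole form nondegenerate by a much smaller generic perturbation vanishing on $V_n$. This is possible because all closed orbits other than $\gamma_*$ avoid $V_n$. Take both perturbations so small that (3.2) persists.

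The implicit function theorem gives (a). Near any $\gamma\ne\gamma_*$ the vector fields converge in $C^1$. So the normalized differences $\delta_n(t)-\gamma_n(t)$ subconverge to nonzero $q$-periodic solutions of the linearized equation, which gives (b). ∎

### 3.3 The main proposition

**Proposition 3.3.**

*(i) Let $\gamma_*$ be a closed orbit, and let $K$ satisfy $c\sqrt K\ge T(\gamma_*)$. There is an orbit set of class $\Gamma$ and action at most $c\sqrt K$, in which $\gamma_*$ has some multiplicity $M\ge0$, and there is a nonnegative linking class $y$, such that*
$$\|\partial y\|\le2c\sqrt K,\qquad\langle y,\gamma_*\rangle\ge\frac{K+1}{M+1}-1.$$

*(ii) If $\mu\in\mathcal M$ is ergodic and not carried by a closed orbit, there is a nonnegative linking class $y$ with $\langle y,\mu\rangle>0$.*

*Proof.* We prove both parts together, taking $K=1$ in (ii). Put $L=c\sqrt K$. Let $P$ be the compact union of the closed orbits of period at most $L$, and put $\Omega=Y\setminus P$.

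Choose a countable set $\mathcal D$ of closed orbits in $P$ whose normalized measures are dense among those of all closed orbits in $P$. In (i), include $\gamma_*$ as the distinguished member. Let $\lambda_n$ be given by Lemma 3.2, with flows $\phi_n^t$.

Choose points $z_n$ on no closed orbit of $\lambda_n$, as follows.

- In (i), take $z_n\in\operatorname{int}V_n\setminus\gamma_*$.
- In (ii), we have $\mu(\Omega)=1$. Take $z_n\to z\in\Omega\cap\operatorname{supp}\mu$.

Choose generic $J_n$ converging in $C^\infty_{loc}$ over $\Omega$ to a $\lambda$-compatible $J$. Fact 3.1 gives orbit sets $\alpha_{n,k}$ and curves $C_{n,k}$. Put $y_n=\sum_ky_{C_{n,k}}$.

We pass to subsequences freely. Thus $\alpha_{n,k}$ converges to an orbit set $\alpha_k$ of $\lambda$, of class $\Gamma$ and action at most $L$. Let $B\subset P$ be the union of the orbits in the $\alpha_k$.

**Step 1: the pigeonhole estimate in (i).** The pairings in this step are for $\lambda_n$. We claim that $\langle y_C,\gamma_*\rangle>0$ for each $C=C_{n,k}$.

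Suppose not. Since $\theta_n$ is irrational, (3.1) shows that $C$ has no end at $\gamma_*$ and misses $\mathbb R\times\gamma_*$. So $C\cap(\mathbb R\times V_n)$ is compact, and $y_C$ vanishes on $H_1(V_n)$.

Choose a point $x$ slightly before $z_n$ on its orbit and outside the projection of $C$. Follow the orbit from $x$ through $z_n$ until it returns very near $x$. Close it up by a short path missing the projection of $C$. By positivity of intersections, $y_C$ is positive on this loop in $V_n$. This contradiction proves the claim.

Let $a_k$ be the multiplicity of $\gamma_*$ in $\alpha_{n,k}$. We may assume that $M_0=\max_k a_k$ is independent of $n$. The partial sums
$$S_k=\sum_{j\le k}\langle y_{C_{n,j}},\gamma_*\rangle$$
increase strictly from $S_0=0$. By (2.1), $S_k\equiv\theta_n(a_k-a_0)\pmod 1$.

Some value of $a_k$ occurs for at least $(K+1)/(M_0+1)$ indices $k$. The corresponding $S_k$ differ by nonzero integers. Hence
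$$\langle y_n,\gamma_*\rangle=S_K\ge D:=\frac{K+1}{M_0+1}-1.\tag{3.3}$$
One of the limits $\alpha_k$ contains $\gamma_*$ with multiplicity $M\ge M_0$. It is the orbit set required in (i).

**Step 2: the curves over $\Omega$.** Let $s$ be the $\mathbb R$-coordinate. By Stokes's theorem, $\int_{C_{n,k}}d\lambda_n\le L$, and the integral of $ds\wedge\lambda_n$ over the part of $C_{n,k}$ above a unit $s$-interval is at most $L$.

We use compactness for holomorphic currents: a sequence with locally bounded area subconverges to a holomorphic current, both as currents and locally in the Hausdorff sense. No genus bound is needed. See [T3, Proposition 3.3], and [DW, §4] or [Pr] for varying $J$. Thus any sequence of $\mathbb R$-translates of the $C_{n,k}$ subconverges in $\mathbb R\times\Omega$ to a $J$-holomorphic current $C_\infty$.

For $x\in\Omega$, the holomorphic immersion $(s,t)\mapsto(s,\phi^tx)$ meets $C_\infty$ at a discrete set of parameters. Otherwise, by unique continuation, $C_\infty$ would contain its whole image. The orbit of $x$ has length greater than $L$, so this would violate the bound on $\int ds\wedge\lambda$.

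Isolated intersections of holomorphic curves are positive, so they persist. We obtain:

> $(*)$ Suppose $(s_n,x_n)\in C_{n,k}$ and $x_n\to x\in\Omega$. Along a subsequence, there are $\epsilon\in(0,1)$ and a neighborhood $W$ of $x$ such that $C_{n,k}$ meets $(s_n-\epsilon,s_n+\epsilon)\times\phi_n^{(-\epsilon,\epsilon)}(x')$ for all $x'\in W$.

In (ii), apply $(*)$ to $(0,z_n)$ and fix the resulting $W$ and $\epsilon$.

In the situation of $(*)$, the part of $C_{n,k}$ with $|s-s_n|<1$ covers a transverse disc of fixed size when projected along the flow. So its $d\lambda_n$-area is bounded below. Arguing by contradiction, such a lower bound holds uniformly for large $n$ and for $x_n$ in any given compact subset of $\Omega$.

The total $d\lambda_n$-area is at most $L$. So the part of $C_{n,k}$ over a compact subset of $\Omega$ lies above a bounded number of unit $s$-intervals, and it has bounded area. This has two consequences.

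1. For each loop in $\Omega$, the values of $y_n$ on it are bounded. Indeed, they are integrals over the curves of a fixed Thom form with compact support in $\Omega$.
2. Let $X\subset\Omega$ be the relatively closed set of accumulation points, as $n\to\infty$, of the projections of the $C_{n,k}$. After a diagonal subsequence, $X$ lies in the projections of countably many limits $C_\infty$. So $X$ meets each orbit in a countable set, and it has measure zero for every invariant measure.

**Step 3: the limit class.** The classes $y_n$ need not be bounded, so we cannot simply take their limit.

For large $n$, all the $\alpha_{n,k}$ lie in a fixed tubular neighborhood of $B$. Restricting $y_n$ to the complement of this neighborhood defines $y_n'\in H^1(Y\setminus B;\mathbb Z)$, with $\partial y_n'=\alpha_K-\alpha_0$. On any fixed loop in $Y\setminus B$, the classes $y_n$ and $y_n'$ agree for large $n$.

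For $\gamma\in\mathcal D$ we claim that
$$\langle y_n,\gamma_n\rangle_{\lambda_n}-\langle y_n',\gamma\rangle_\lambda\longrightarrow0.\tag{3.4}$$
This is clear if $\gamma\not\subset B$. Otherwise write the part of $\partial y_n$ near $\gamma$ as $a\gamma_n+\sum a_\delta\delta$, where $\delta$ goes $q_\delta$ times along $\gamma$. The number of terms and all these integers are bounded. With $\ell$ a fixed longitude, the two pairings are
$$y_n(\ell)+a\theta_{\gamma_n}+\sum a_\delta\operatorname{wind}(\delta,\gamma_n)\qquad\text{and}\qquad y_n(\ell)+\Big(a+\sum a_\delta q_\delta\Big)\theta_\gamma .$$
So (3.4) follows from Lemma 3.2(a) and (b).

Fix one of the classes $y_n'$ and call it $y'$. Write $y_n'=y'+v_n$ with $v_n\in H^1(Y;\mathbb Z)$. By consequence 1, we may assume that the restriction of $v_n$ to the image of $H_1(\Omega)$ is independent of $n$. Consider these conditions on $v\in H^1(Y;\mathbb R)$:

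- $v$ agrees with the $v_n$ on the image of $H_1(\Omega)$.
- $v(h)\ge-\inf\{\langle y',\gamma\rangle:\gamma\in\mathcal D,\ [\gamma]=h\}$ for each class $h$ of a member of $\mathcal D$.
- In (i), $\langle y'+v,\gamma_*\rangle\ge D$.

Only finitely many classes $h$ occur, since the periods are bounded. So this is a finite system of linear equations and inequalities. By (3.1), (3.3) and (3.4), the $v_n$ satisfy it up to errors tending to zero. Polyhedral cones are closed, so the system has an exact solution $v$.

Put $y=y'+v$. Then $\|\partial y\|\le2L$, and in (i) we have $\langle y,\gamma_*\rangle\ge D\ge\frac{K+1}{M+1}-1$. The class $y$ is nonnegative on $\mathcal D$. By continuity, it is nonnegative on every closed orbit in $P$.

**Step 4: measures on $\Omega$.** Let $\mu'$ be ergodic with $\mu'(\Omega)=1$. By consequence 2, we can choose a recurrent, Birkhoff-typical point $x\notin X$. Some ball around $x$ in $\Omega$ misses the projections of the curves for large $n$.

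When $\phi^\tau x$ lies in this ball, close the orbit segment inside the ball to get a loop $\ell_\tau\subset\Omega$. By the ergodic theorem, $y(\ell_\tau)/\tau\to\langle y,\mu'\rangle$.

For fixed $\tau$ and large $n$ we have $y(\ell_\tau)=y_n(\ell_\tau)$. This number counts the intersections of the curves with $\mathbb R\times\phi_n^{[0,\tau]}(x)$, and all of these are positive. Hence $\langle y,\mu'\rangle\ge0$. Every other ergodic measure is carried by a closed orbit in $P$, so $y$ is nonnegative.

In (ii), take $\mu'=\mu$. Since $\mu(W)>0$, the orbit of $x$ visits $W$ at a set of $2\epsilon$-separated times of positive frequency. By $(*)$, each such visit contributes a different intersection. Thus $\langle y,\mu\rangle>0$. ∎

### 3.4 Proof of Theorem B

In Proposition 3.3(i) we have $M\le c\sqrt K/T(\gamma_*)$. So $\langle y,\gamma_*\rangle>0$ for large $K$. Together with (ii), this shows that every ergodic measure pairs positively with some nonnegative class.

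The measures annihilated by all nonnegative classes form a closed face of $\mathcal M$. It has no extreme point, so it is empty. By compactness of $\mathcal M$, some finite sum of nonnegative classes is positive. Positivity is an open condition in $H^1(Y\setminus B;\mathbb R)$. So there is a **positive primitive integral linking class** $y_+$.

We finish with the Schwartzman–Fried argument [Fr1]; compare [CDHR]. Let $B$ be any finite union of closed orbits containing the support of $\partial y_+$. Represent $y_+$ on $Y_B$ by a form $\zeta$, and put $\zeta_\tau=\frac1\tau\int_0^\tau(\phi^t)^*\zeta\,dt$.

For large $\tau$ we have $\zeta_\tau(R)>0$ everywhere. Otherwise a limit of long orbit segments would be an invariant measure pairing nonpositively with $y_+$. So $\zeta_\tau$ defines a fibration $Y_B\to S^1$ transverse to the flow. Its fibre $\Sigma$ is a compact connected cross-section of the flow on $Y_B$.

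Now take $B$ to be exactly the support of $\partial y_+$. Start with a form $\zeta$ equal to $a\,dt+b\,d\arg w$ near each component of $B$, where $b\ne0$. The flow preserves the oriented meridians of the boundary tori, so $\zeta_\tau$ is nonzero on their tangent vectors. Therefore $\Sigma\to Y$ is an immersion, and it is a Birkhoff section. ∎

## 4. Cohomology classes of one sign

**Proposition 4.1.** *Let $\eta=[\beta]\in H^1(Y;\mathbb R)$. Assume that:*

*(a) $\eta(\gamma)\ge0$ for every closed orbit $\gamma$;*

*(b) the time average of $\beta(R)$ vanishes along almost every orbit, for the volume $\lambda\wedge d\lambda$.*

*Then $\eta(\gamma)=0$ for every closed orbit $\gamma$.*

Throughout this section, $B$ contains the support of $\partial y_+$, the surface $\Sigma\subset Y_B$ is the cross-section from §3.4, and $f$ is its smooth return map. On the interior $\Sigma^\circ$, the form $d\lambda$ is an area form of finite total area. The form $f^*\lambda-\lambda$ is the differential of the return time.

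For an $f^k$-invariant probability measure $\mu$, let $\eta(\mu)$ be the $\mu$-mean of the integral of $\beta$ along the trajectory from $x$ to $f^kx$. By (b), $\eta(\mu)=0$ whenever $\mu$ is absolutely continuous.

We use the Nielsen–Thurston classification [FLP] and the following theorems.

- **Katok** [Ka; KH, Supplement]. An ergodic measure of positive entropy for a smooth diffeomorphism of a compact surface is a weak limit of measures on hyperbolic periodic orbits with transverse homoclinic points.
- **Atkinson** [At]. Let $F$ be ergodic on a probability space, $u$ integrable with mean zero, and $E$ a set of positive measure. For arbitrarily large $n$ there is $x\in E\cap F^{-n}E$ with $|\sum_{j<n}u(F^jx)|<1$.
- **Fried** [Fr2]. The interior closed orbits of a pseudo-Anosov suspension span its real first homology. (Their closed cone is dual to the cone over a face of the Thurston norm ball.)
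- **Bonatti–Guillou** [Gu]. Let a homeomorphism of the closed annulus be isotopic to the identity and have no fixed point. Then some essential simple closed curve, or some simple arc joining the two boundary circles, is disjoint from its image.
- **Le Calvez–Tal** [LT2, Theorem B]. Let $G$ be a homeomorphism of the open annulus, isotopic to the identity, with no topological horseshoe. Extend it to the sphere by adding the two ends. Write $x\rightsquigarrow x'$ if every neighborhood of $x$ has a positive iterate meeting any given neighborhood of $x'$. Then fixed points in the annulus that lie on a common $\rightsquigarrow$-cycle in the sphere have equal rotation numbers.

About topological horseshoes we need only that they are compact sets, invariant under a power of $G$, with positive entropy.

### 4.1 Positive entropy

The next proof combines a horseshoe with Atkinson's theorem. This follows the approach to Boyland's conjecture on the torus in [AZ]; see also [LT1].

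**Lemma 4.2.** *Every ergodic measure $\mu$ of positive entropy, for any power of $f$, has $\eta(\mu)=0$.*

*Proof.* By Katok's theorem and (a), it suffices to exclude a hyperbolic periodic orbit in $\Sigma^\circ$ with a transverse homoclinic point and with $\eta>0$. Such an orbit lies in a horseshoe. Periodic points with $\eta>0$ are dense in that horseshoe, since one can insert many turns around the given orbit.

By the local product structure, we can choose periodic points $p_-,p,p_+$ of the horseshoe as follows. The points $p_\pm$ are opposite corners of a small rectangle $\Pi$ bounded by their local stable and unstable manifolds. The point $p$ lies in the interior of $\Pi$, and its orbit has $\eta>0$.

Let $F$ be a high power of $f$ fixing these three points with positive eigenvalues. The stable and unstable sides of $\Pi$ satisfy
$$F(\partial^s\Pi)\subset\partial^s\Pi,\qquad F^{-1}(\partial^u\Pi)\subset\partial^u\Pi.\tag{4.1}$$
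By the inclination lemma, there are thin strips $V_\pm\subset\Pi$ along the whole stable sides through $p_\pm$, such that $H_\pm=F(V_\pm)\subset\Pi$ are thin strips along the whole unstable sides through $p_\pm$. Let $\Delta\subset\operatorname{int}\Pi$ be a small disc around $p$ missing all four strips.

Identify $\Pi$ with one of its lifts to the universal cover of $\Sigma$. Choose $\beta$ to vanish near $\Pi$. Suppose $g$ is a lift of $F^n$, $n\ge1$, and that $x$ and $gx$ both lie in $\Pi$. Let $\eta(g)$ be the integral of $\beta$ along the trajectory from $x$ to $F^nx$. It depends only on $g$, because $g$ determines the homotopy class of this trajectory closed up in $\Pi$. Let $h_\pm$ and $h$ be the lifts of $F$ fixing $p_\pm$ and $p$.

*Claim: if $x,gx\in\Delta$, then $\eta(g)\ge-2\max_\pm\eta(h_\pm)$.*

Join $gx$ to $\partial^u\Pi$ by an arc $a$ in $\Pi\setminus(V_+\cup V_-)$. By (4.1), the arc $g^{-1}a$ avoids all lifts of $\partial^s\Pi$ and ends on a lift of $\partial^u\Pi$. It starts at $x$. So for some sign $i$ it crosses $H_i$ from one long side to the other.

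Let $b$ be any path crossing $H_i$ lengthwise and avoiding $\partial^u\Pi$. Then $b$ meets $g^{-1}a$, so $gb$ meets $a$. By (4.1), $gb$ avoids all lifts of $\partial^u\Pi$ and ends on lifts of $\partial^s\Pi$. So a subpath of $gb$ crosses some $V_j$ between its long sides. The image of that subpath under $h_j$ crosses $\Pi$ between its stable sides, and so it crosses $V_i$. Applying $h_i$ gives a lengthwise crossing of $H_i$ again.

We now use the "stretching along paths" argument of [PZ]. Let $Z$ be the disjoint union over $j=\pm$ of the compact sets $\{z\in H_i: gz\in V_j,\ h_jgz\in V_i\}$. Define $\Psi:Z\to H_i$ to be $h_ih_jg$ on the $j$-th set. Take coordinates $(u_1,u_2)\in[0,1]^2$ on $H_i$, with $u_1$ lengthwise.

The compact set $\{z\in Z:u_1(\Psi z)=u_1(z)\}$ meets every path $b$ as above. Hence it contains a continuum joining $u_2=0$ to $u_2=1$. The function $u_2\circ\Psi-u_2$ has a zero on this continuum. So $\Psi$ has a fixed point. Applying (a) to its orbit gives $\eta(g)+\eta(h_j)+\eta(h_i)\ge0$, which proves the claim.

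Given $N$, choose a neighborhood $E$ of $p$ with $h^jE\subset\Delta$ for $0\le j\le N$. By (b), Atkinson's theorem applies to an ergodic component of area that charges $E$. We get a trajectory from $x\in E$ to $F^nx\in E$, with $n>N$, along which $\int\beta<1$.

Its part from $F^Nx$ to $F^nx$ starts and ends in $\Delta$, and has $\int\beta<1-N\eta(h)$. Since $\eta(h)>0$, this contradicts the claim for large $N$. ∎

The next lemma is an application of Handel's global shadowing [Ha].

**Lemma 4.3.** *Let $g$ be an orientation-preserving homeomorphism of a compact surface $S$ with $\chi(S)<0$. Let $\kappa$ be a real degree-one cohomology class of its mapping torus that vanishes on all ergodic measures of positive entropy. Then $\kappa$ vanishes on each pseudo-Anosov piece of the mapping torus, and hence on the boundary tori of that piece.*

*Proof.* Let $\psi$ be the Nielsen–Thurston representative. After taking a power, let $S_0$ be an invariant pseudo-Anosov component, with stretch factor $\Lambda>1$. Suppose $\kappa$ is nonzero on its suspension.

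By Fried's theorem, after changing the sign of $\kappa$, some interior periodic orbit has $\kappa>0$. In a Markov partition, concatenate two different loops that each follow this orbit for a long time. This gives an ergodic $\psi$-measure $m$ on $\operatorname{int}S_0$ with positive entropy. It is a limit of periodic measures on which $\kappa\ge\kappa_0$, for some $\kappa_0>0$.

The two transverse measures, extended by zero outside $S_0$, define deck-invariant path pseudometrics $d_u,d_s$ on the universal cover of $S$. A lift $\tilde\psi$ multiplies them by $\Lambda$ and $\Lambda^{-1}$. Let $\tilde g$ be the corresponding lift of $g$.

Call $(x,p)$ a *pair* if $x$ is $g$-periodic, $p\in\operatorname{int}S_0$ is $\psi$-periodic, and they have lifts whose orbits stay a bounded distance apart. Every such $p$ belongs to a pair, because its Nielsen class has nonzero index.

For a pair, the finite number $a=\sup_nd_u(\tilde g^n\tilde x,\tilde\psi^n\tilde p)$ satisfies $\Lambda a\le a+C$, with $C$ independent of the pair. So $a$ is uniformly bounded. The same holds for $d_s$.

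Let $(x,p)$ and $(x',p')$ be pairs, with $x$ and $x'$ so close that their orbits stay close for $|n|\le N$. The uniform bounds give $(d_u+d_s)(\tilde p,\tilde p')\le C'\Lambda^{-N}$. Thus $x\mapsto p$ is well defined and uniformly continuous. It extends to a semiconjugacy from a compact $g$-invariant set to $\psi$ on $S_0/\partial S_0$.

Take a limit $\mu$ of the $g$-periodic measures paired with those converging to $m$. Paired orbits have the same mean value of $\kappa$, so $\kappa(\mu)\ge\kappa_0$. Since $m$ is ergodic, almost every ergodic component of $\mu$ projects to $m$, and so has positive entropy. This gives $\kappa(\mu)=0$, a contradiction. ∎

### 4.2 Twisting

An *annulus over $f$* consists of a closed annulus $\bar A$ with interior $A$, a homeomorphism $G$ of $\bar A$ isotopic to the identity, and a local homeomorphism $\pi:A\to\Sigma^\circ$ with $\pi G=f^k\pi$ for some $k\ge1$. The main examples are annular covers, compactified in the usual way by their boundary at infinity.

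Pulling back by $\pi$ makes $G$ an exact area-preserving diffeomorphism of $A$. The total area may be infinite. Fix a lift of $G$, so that rotation numbers are real numbers.

The mapping torus of $G|_A$ is homotopy equivalent to a torus, and it maps to $Y$. Pulling back $\eta$ gives an affine function $e:\mathbb R\to\mathbb R$ such that
$$\eta(\pi_*\mu)=e(\operatorname{rot}\mu)$$
for every invariant probability measure $\mu$ on $A$. To see this, close up recurrent orbits. The fibres of $\pi$ are countable, so $\pi_*$ preserves entropy. Lemma 4.2 gives
$$e(\operatorname{rot}\mu)=0\quad\text{for every ergodic }\mu\text{ of positive entropy}.\tag{4.2}$$

We also have a Poincaré–Birkhoff property.

> **(PB)** If $G$ has invariant measures on $\bar A$ with rotation numbers strictly on both sides of an integer $s$, then it has a fixed point with rotation number $s$.

Otherwise the lift, shifted by $-s$, descends to a map without fixed points on a high finite cover of $\bar A$. Apply the Bonatti–Guillou theorem there. Exactness excludes an essential closed curve disjoint from its image. An arc disjoint from its image forces all rotation numbers to lie weakly on one side of $s$. This proves (PB).

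**Lemma 4.4.** *If the two boundary rotation numbers of an annulus over $f$ differ, then $e\equiv0$.*

*Proof.* Suppose $e\not\equiv0$. Let $I$ be the open interval between the boundary rotation numbers. By (PB) for powers of $G$, and by (a), we have $e\ge0$ on $I$. Hence $e>0$ on $I$.

Identify $\bar A$ with a round annulus in $\mathbb C$ so that $e$ is nondecreasing and the outer boundary has the larger rotation number. After taking a power, $I$ contains integers $s_0<s_1$.

**Step 1: passing to an annulus on which $e>0$ for all invariant measures.** Let $X_i\subset A$ be the nonempty compact set of fixed points with rotation number $s_i$. Let $G_t$ be an isotopy from the identity that induces our lift. For distinct fixed points $u,v$, let $\operatorname{lk}(u,v)$ be the winding number of $G_t(u)-G_t(v)$. For $u\in X_i$ and $v\in X_{1-i}$, write $u\prec v$ if $\operatorname{lk}(u,v)=\operatorname{rot}(v)$.

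The relation $\prec$ has no cycle. To see this, blow up the points of a supposed cycle, and take the Nielsen–Thurston decomposition of $G$ on the resulting planar surface. Each boundary circle of a piece is essential in $\bar A$ or encloses a blown-up point. In both cases the pullback of $\eta$ is nonzero on the corresponding torus. By (4.2) and Lemma 4.3, there is no pseudo-Anosov piece.

The surface is planar and all its boundary circles are preserved. So $G$ is isotopic, relative to the chosen points, to a product of Dehn twists about disjoint curves. Two of the points with different rotation numbers are then separated by one of these curves that is essential in $\bar A$. Their linking number is the rotation number of the outer point. So each step of $\prec$ moves strictly outward, and no cycle exists.

The function $\operatorname{lk}$ is locally constant on the compact set $X_0\times X_1$. So $X_0$ and $X_1$ have finite partitions such that $\prec$ depends only on the parts. As there are no cycles, some $u\in X_0\cup X_1$ has no successor.

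Blow up $u$ to get a pair of pants, and let $\bar A'$ be its compactified annular cover corresponding to the outer boundary. With the lift $G'$ of $G$, this is an annulus over $f$ with the same function $e$. Normalize so that the isotopy fixes $u$, and then undo the normalization. This shows two things.

- The boundary rotation numbers of $\bar A'$ are $\operatorname{rot}(u)$ and $\sup I$.
- A fixed point in $A'$ with rotation number $s$ projects to a fixed point $v$ with $\operatorname{lk}(u,v)=\operatorname{rot}(v)=s$. Indeed, its normalized trajectory is freely homotopic in the pair of pants to a power of the outer boundary.

If $u\in X_0$, then (PB) in $\bar A'$, with $s=s_1$, gives a successor of $u$. So $u\in X_1$. If some invariant measure on $\bar A'$ had rotation number below $s_0$, then (PB) with $s=s_0$ would again give a successor. Hence $e(\operatorname{rot}\mu)\ge e(s_0)>0$ for all invariant probability measures on $\bar A'$.

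Two properties follow for $G'$ and its powers.

1. There is no topological horseshoe, by (4.2).
2. No nonempty open set has a relatively compact forward or backward orbit in $A'$. Such an orbit would have finite area, and so would give an absolutely continuous invariant probability measure with $\eta>0$. This contradicts (b).

**Step 2: the contradiction.** By (PB), after taking a power, $G'$ has three fixed points in $A'$ with distinct rotation numbers. We show that every fixed point $x\in A'$ lies on a $\rightsquigarrow$-cycle through one of the two ends.

By property 2, $x\rightsquigarrow$ some end, and some end $\rightsquigarrow x$. If the ends are connected to each other in both directions, we are done.

Otherwise, the forward orbit $W$ of some open neighborhood of one end misses a neighborhood of the other end. The area of $W\setminus G'W$ is, up to sign, the flux of $G'$ across an essential circle. This is zero by exactness. So the closure $\overline W$ in $A'$ is invariant.

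The open sets $\operatorname{int}\overline W$ and $A'\setminus\overline W$ are invariant, their union is dense, and each accumulates at only one end. The point $x$ lies in the closure of one of them. Apply property 2 to its intersections with small neighborhoods of $x$. This shows that $x$ is connected in both directions to the corresponding end.

Two of our three fixed points therefore lie on a common cycle. With property 1, this contradicts the theorem of Le Calvez and Tal. ∎

### 4.3 Proof of Proposition 4.1

Suppose $\eta(\gamma)>0$. Let $B$ contain $\gamma$ and the support of $\partial y_+$. We claim that the invariant measures on all boundary tori of $Y_B$ have proportional classes in $H_1(Y_B;\mathbb R)$.

If $\Sigma$ is a disc, this is trivial. If $\Sigma$ is an annulus, apply Lemma 4.4 to $(\Sigma,f^2)$, for which $e\not\equiv0$.

Now let $\chi(\Sigma)<0$, and use a minimal reducing system. Take a power of $f$ whose Nielsen–Thurston form preserves all pieces and their boundary circles, and is the identity on the periodic pieces.

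Let $\Sigma_1$ be a piece adjacent to the torus of $\gamma$. The class $\eta$ is nonzero on that torus. By Lemmas 4.2 and 4.3, $\Sigma_1$ is periodic. Let $\varphi\in H_1(Y_B)$ be the class of the vertical circle over a point of $\Sigma_1$.

For a boundary circle $b$ of $\Sigma_1$, the compactified annular cover of $\Sigma$ corresponding to $b$ is an annulus over $f$. Choose the lift that fixes the limit set of the adjacent lift of $\Sigma_1$. The boundary rotation number on that side is then $0$, and $e(0)=\eta(\varphi)$. Let $r_b$ be the other boundary rotation number.

- If $b\subset\partial\Sigma$, the invariant measures on its torus have classes that are positive multiples of $\varphi+r_b[b]$.
- If $b$ has a periodic piece on its other side, then $r_b$ is, up to sign, the exponent of the Dehn twist along $b$. This is nonzero by minimality.

For $b$ on the torus of $\gamma$ we have $e(r_b)>0$. Lemma 4.4 gives $r_b=0$, and so $\eta(\varphi)>0$.

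It follows that $e\not\equiv0$ for every boundary circle $b$ of $\Sigma_1$. So $r_b=0$ by Lemma 4.4, and $b$ is not adjacent to a pseudo-Anosov piece by Lemma 4.3. Hence every such $b$ lies in $\partial\Sigma$. Thus $\Sigma_1=\Sigma$, and all the boundary classes are multiples of $\varphi$. This proves the claim.

Consequently, $\eta(\delta)/\langle y_+,\delta\rangle$ has the same positive value for all $\delta\subset B$. We may add any closed orbit to $B$, so this holds for all closed orbits $\delta$.

Since $y_+$ has a positive minimum on $\mathcal M$, there is $a>0$ with $\eta(\delta)\ge aT(\delta)$ for all $\delta$. So orbit sets of class $\Gamma$ have action at most $\eta(\Gamma)/a$. This contradicts Fact 3.1. ∎

## 5. Proofs of Theorem A and Corollary C

### Proof of Theorem A

Let $\mathcal A=\{[\mu]:\mu\in\mathcal M\}$, a compact convex set. The volume $\lambda\wedge d\lambda$ has class zero, because $\int\beta\wedge d\lambda=0$ for closed $\beta$. So $0\in\mathcal A$.

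Let $E\subset H_1(Y;\mathbb R)$ be the smallest subspace containing the classes of all closed orbits and of almost all ergodic components of the volume. We claim that $0$ is an interior point of $\mathcal A\cap E$ in $E$.

Otherwise, some $\eta\in H^1(Y;\mathbb R)$ is nonzero on $E$ and nonnegative on $\mathcal A\cap E$. It satisfies (a) of Proposition 4.1. It is nonnegative on almost all ergodic components of the volume and has mean zero, so it also satisfies (b). By Proposition 4.1 it vanishes on all closed orbits. This contradicts the minimality of $E$.

Now fix a closed orbit $\gamma$. By the claim, there are $\epsilon>0$ and $\mu\in\mathcal M$ with $[\mu]=-\epsilon[\gamma]$. The invariant measure $\nu=\mu+\epsilon\gamma$ has class zero.

Apply Proposition 3.3(i) to $\gamma$. Since $y$ is nonnegative, Lemma 2.1 gives
$$\frac{K+1}{M+1}-1\le\langle y,\gamma\rangle\le\epsilon^{-1}\langle y,\nu\rangle\le C'\sqrt K,$$
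with $C'$ independent of $K$. So $M\to\infty$ as $K\to\infty$. Removing $M\gamma$ from the orbit set in Proposition 3.3(i), we get
$$\Gamma-M[\gamma]\in\mathcal O(\lambda)\quad\text{for arbitrarily large }M.$$

Let $\mathcal C\subset H_1(Y;\mathbb R)$ be the convex cone of finite nonnegative combinations of classes of closed orbits. Dividing by $M$ shows that $-[\gamma]\in\overline{\mathcal C}$. This holds for every $\gamma$, so $\overline{\mathcal C}$ is a linear subspace. A convex set contains the relative interior of its closure, so $\mathcal C=\overline{\mathcal C}$.

Therefore $[\gamma]+\sum a_i[\gamma_i]=0$ in real homology, for some closed orbits $\gamma_i$ and real numbers $a_i\ge0$. This linear system is rational, so the $a_i$ can be chosen rational. Clear denominators and multiply by the order of the torsion subgroup of $H_1(Y;\mathbb Z)$. The result is a null-homologous orbit set containing $\gamma$.

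Removing one copy of $\gamma$ from it shows that $-[\gamma]\in\mathcal O(\lambda)$, so $\mathcal O(\lambda)$ is a group. Closed orbits exist by [T1], so the strong Weinstein conjecture follows. ∎

### Proof of Corollary C

There are at least two closed orbits [CH]. Suppose there are finitely many, and at least three. We argue as in [CDR]. Let $B$ be their union and let $(\Sigma,f)$ be as in §3.4. Then $\Sigma$ has at least three boundary circles, and $f$ has no interior periodic point.

There is no pseudo-Anosov piece, since positive entropy would give interior periodic points by Katok's theorem. By (PB), whose proof uses only exactness, there is no twisting along a reducing curve. So some power $F$ of $f$ is isotopic to the identity.

Collapse each boundary circle to a point. Then $F$ becomes an area-preserving homeomorphism of a closed surface. It is isotopic to the identity, has finitely many periodic points, and has at least three fixed points.

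In genus zero this is impossible by Franks's theorem [Fk]. In positive genus, $F$ has zero flux because $F^*\lambda-\lambda$ is exact, so it is a Hamiltonian homeomorphism. Such a map has infinitely many periodic points by Le Calvez's theorem [LC]. This is again a contradiction. ∎
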